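\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\relu}{\mathrm{ReLU}}
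\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Time}{\mathrm{Time}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\allowdisplaybreaks

\title{Hardness of Learning Intersections of Two Halfspaces\\ with Massart Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider distribution-free learning with Massart noise, where each label is flipped with an unknown, example-dependent probability of at most $\eta<1/2$. A halfspace on $\R^d$ can be learned in this model to error $\eta+\eps$ in time $\poly(d/\eps)$. We show that this guarantee is out of reach already for intersections of \emph{two} halfspaces, for every constant $\eta\in(0,1/2)$ and with no restriction on the hypothesis. First, every Statistical Query (SQ) algorithm for the task has complexity $d^{\Omega(\sqrt{\log(1/\eps)})}$, although $\poly(d/\eps)$ samples suffice. This holds even for factorizable distributions with an inverse polynomial margin, for which the noiseless problem is solvable in polynomial time. Second, a polynomial-time learner of any kind would solve Learning Parity with Noise, in dimension $n$ and at constant noise rate, in time $2^{O(n^{3/4})}$. The construction also gives an SQ lower bound of $d^{\Omega(\log(1/\eps))}$ for well-specified regression with three ReLUs.
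\end{abstract}

\section{Introduction}

Learning an intersection of two halfspaces under an arbitrary distribution is one of the oldest problems of learning theory~\cite{MP69,Bau90}. The class has VC dimension $O(d)$, yet the fastest known algorithm, due to Alman, Patel and Servedio~\cite{APS26}, takes time $2^{\tilde O(\sqrt d)}$. With an inverse polynomial margin, quasi-polynomial time suffices~\cite{KS08}. If in addition the distribution is \emph{factorizable}, meaning that the projections of an example to the relevant plane and to its orthogonal complement are independent, then Diakonikolas, Ma, Ren and Tzamos~\cite{DMRT25} achieve polynomial time.

The known hardness results either restrict the learner or let the number of halfspaces grow. For two halfspaces, there are lower bounds against restricted hypothesis classes~\cite{BR92,KS11}, against polynomial threshold representations~\cite{OS10,She13a,She13b}, against linear embeddings~\cite{BMT21,BJ26}, and against \emph{correlational} statistical queries~\cite{DMRT25}. The last of these shows how much the restrictions matter, since its hard instances are solved in polynomial time by the algorithm of the same paper. For general Statistical Query (SQ) algorithms, Tiegel~\cite{Tie24} proved a lower bound of $d^{\Omega(m)}$ for $m$ halfspaces; see also~\cite{PV26}. Cryptographic hardness likewise needs $m=\omega(1)$~\cite{KS09,DV21,Tie24,Var26}.

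Here we consider the problem in the presence of Massart noise~\cite{Slo88,MN06}.

\begin{definition}[Massart Noise]
Let $\eta\in(0,1/2)$ and $f:\R^d\to\{\pm1\}$. A distribution on $\R^d\times\{\pm1\}$ is \emph{$\eta$-Massart for $f$} if $\Pr[y\ne f(\bx)\mid \bx]\le\eta$ almost surely. The error of a hypothesis $h$ is $\Pr[h(\bx)\ne y]$.
\end{definition}

For one halfspace this model is well understood. Error $\eta+\eps$ is achievable in polynomial time~\cite{DGT19,CKMY20,DKT21}, and substantially smaller error is not, in the SQ model or under lattice assumptions~\cite{DK22,NT22,DKMR22}. Thus $\eta+\eps$ is the benchmark for efficient learning. It was asked in~\cite{DGT19} which other classes admit efficient algorithms in this model. The boosting algorithm of~\cite{DIK+21} meets the benchmark for unions of any constant number of axis-aligned rectangles. For halfspaces in general position, the first case was unresolved:
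\begin{center}
\emph{Can an intersection of two halfspaces be learned with Massart noise\\ to error $\eta+\eps$ in time $\poly(d/\eps)$?}
\end{center}
We show that the answer is no, unconditionally for SQ algorithms, and for all algorithms under a subexponential hardness assumption on Learning Parity with Noise (LPN). To our knowledge, these are the first super-polynomial lower bounds of either kind for a constant number of halfspaces in a distribution-free setting where one halfspace is efficiently learnable.

\subsection{Our Results}

\noindent{\bf SQ Model Basics}
An SQ algorithm~\cite{Kea98,FGR+13} sees the input distribution only through approximate expectations, which it may choose adaptively.

\begin{definition}[STAT Oracle]
For a distribution $D$ on labeled examples, the oracle $\mathrm{STAT}(\tau)$ takes a function $q$ with values in $[-1,1]$ and returns any number within $\tau$ of $\E_{(\bx,y)\sim D}[q(\bx,y)]$. The parameter $\tau$ is the \emph{tolerance}.
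\end{definition}

\noindent The number of queries is a proxy for running time, and $1/\tau^2$ is a proxy for sample size. Throughout, $d$ is sufficiently large, $c>0$ is a sufficiently small absolute constant, and algorithms succeed with probability at least $2/3$.

\medskip
\noindent{\bf Main Results} Our first theorem is unconditional.

\begin{theorem}[SQ Lower Bound for Two Halfspaces]\label{thm:sq}
Let $2^{-c\log^2 d}\le\eps\le c$, and let $\eta\in(0,1/2)$ satisfy $\eta(1-2\eta)\ge\sqrt\eps$. Suppose that an SQ algorithm outputs a hypothesis of error at most $\eta+\eps$ whenever its input is $\eta$-Massart for an intersection of two halfspaces on $\R^d$. Then it uses $2^{d^{\Omega(1)}}$ queries or some query of tolerance $d^{-\Omega(\sqrt{\log(1/\eps)})}$.
\end{theorem}

In the problem $\mathrm{LPN}_{n,\zeta}$~\cite{BFKL93}, an oracle supplies independent pairs $(v,\beta)$ with $v$ uniform in $\F_2^n$. In the \emph{planted} case, $\beta$ is the bit $\langle v,s\rangle$ flipped with probability $\zeta$, for one uniformly random secret $s$. In the \emph{null} case, $\beta$ is an independent fair bit. The task is to tell the cases apart with constant advantage. For constant $\zeta$, the best known running time is $2^{O(n/\log n)}$~\cite{BKW03}.

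\begin{theorem}[LPN Hardness for Two Halfspaces]\label{thm:lpn}
Fix rational $\eta,\zeta\in(0,1/2)$. Suppose that an algorithm learns intersections of two halfspaces on $\{0,1\}^d$, with integer weights and thresholds of magnitude at most $d$, to error $\eta+1/d$ under $\eta$-Massart noise. Let $\Time(d)\ge d$ bound its running time and the time to evaluate its hypothesis. Then $\mathrm{LPN}_{n,\zeta}$ is solvable in time $\poly(\Time(d))$ for some $d=2^{\Theta(n^{3/4})}$.
\end{theorem}

In particular, there is no polynomial-time learner unless LPN is solvable in time $2^{O(n^{3/4})}$. The construction behind Theorem~\ref{thm:sq} also applies to neural networks of constant size.

\begin{theorem}[SQ Lower Bound for Three ReLUs]\label{thm:relu}
Let $2^{-d^c}\le\eps\le c$. Consider the distributions on $\R^d\times\{\pm1\}$ for which $\E[y\mid\bx]=g(\bx)$ has the form $\sum_{i=1}^3\pm\relu(\mathbf w_i\cdot\bx+b_i)$, with $\|\mathbf w_i\|_2\le2$ and $|b_i|\le\sqrt d$. An SQ algorithm that, on every such input, outputs $h$ with $\E[(h(\bx)-g(\bx))^2]\le\eps$ uses $2^{d^{\Omega(1)}}$ queries or some query of tolerance $d^{-\Omega(\log(1/\eps))}$.
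\end{theorem}

We make four comments. First, empirical risk minimization reaches error $\eta+\eps$ with $O(d/\eps^2)$ samples, so Theorems~\ref{thm:sq} and~\ref{thm:lpn} are information-computation gaps. Second, the instances of Theorem~\ref{thm:sq} are factorizable with margin $1/\poly(d)$ (Remark~\ref{rem:margin}). Hence the guarantee of~\cite{DMRT25} has no SQ counterpart under Massart noise. Third, one ReLU is learnable in polynomial time in the model of Theorem~\ref{thm:relu} when the examples are bounded~\cite{KKKS11}, and our lower bound persists for bounded examples. The correlational lower bounds of~\cite{DKKZ20,GGJ+20} for one hidden layer need a growing number of units. Fourth, our proofs use the noise in an essential way. We do not settle the noiseless problem, and we do not know whether the exponent $\sqrt{\log(1/\eps)}$ is optimal.

\subsection{Overview of Techniques}

Our starting point is the lower bound of Diakonikolas, Kane, Pittas and Zarifis~\cite{DKPZ24} for learning truncated Gaussians. They show that a planar Gaussian with a \emph{product set} removed can match $k$ moments of the standard Gaussian $G$. Their argument confines the discrepancy to the far tails and then cancels it with a small polynomial, a repair step that goes back to~\cite{DKS17}. Placed in a hidden plane, such a distribution has SQ complexity $d^{\Omega(k)}$~\cite{DKS17,DKPZ21}. The negative examples of an intersection of two halfspaces also lie in the complement of a product set, namely a quadrant. If we put the corner of the quadrant far in the tail, the same idea lets us place an \emph{arbitrary} measure of small mass near the corner and hide it by adjusting the Gaussian bulk.

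The difficulty is that the examples labeled $+1$ must match moments too, and no distribution on a remote quadrant does so. Noise helps, because it puts a copy of the bulk among these examples. This alone proves nothing: if only an $\eta$ fraction of the labels are $+1$, the constant hypothesis $-1$ already has error $\eta$. We need the fraction to \emph{exceed} $\eta$. This reduces to finding a signed measure $\psi$ that is nonnegative on the quadrant, nonpositive elsewhere, and has the same first $k$ moments as $G$. For a remote halfspace there is no such measure, as one sees by integrating the defining affine function.

For a quadrant, \emph{every} list of moments is realized by a signed measure with these signs (Lemma~\ref{lem:quadrant}). In~\cite{DKPZ24} the removed set has $k$ intervals on each axis. Our removed set has one, and $O(k)$ intervals per axis appear instead in the support of $\psi$, at geometrically decreasing distances from the corner. The lemma is a quantitative form of the observation of Minsky and Papert~\cite{MP69} that no polynomial sign-represents a quadrant, developed in~\cite{OS10,She13a,BMT21}. It is not new in substance: Bun and Juvekar~\cite{BJ26} prove essentially its dual, and~\cite{DMRT25} uses the case of vanishing moments. We include a short proof of the form we need. The measure $\psi$ has total mass $2^{O(k^2)}$ and must be scaled down by this factor before it can be hidden, which is why $k\approx\sqrt{\log(1/\eps)}$.

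For Theorem~\ref{thm:lpn}, we move $\psi$ to a cube $\{0,1\}^\kappa$ using halfspaces with a modular structure, following Sherstov~\cite{She13a,She13b}, and a local interpolation argument in the spirit of~\cite{RS10}. The $\kappa$ relevant bits are parities computed from Reed--Solomon shares of the LPN secret. They become linear functions of the example under a table encoding; related encodings appear in~\cite{DV21,BBTV25,Var26}. One noisy parity changes the probability of a point of the cube by only a constant factor, whereas we need isolated spikes of height $2^{O(k^2)}$. We therefore impose $r=\Theta(k^2)$ random noisy parities that are all satisfied at one chosen point. At that point their effects multiply, and elsewhere they average out. This needs $\kappa=\Theta(rk)$ bits and accommodates a secret of length $n=k\kappa=\Theta(\kappa^{4/3})$, which gives the exponent $3/4$.

\section{Preliminaries}

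\noindent{\bf Basic Notation}
We write $G=\cN(\mathbf 0,\bI_2)$, and we identify an absolutely continuous measure with its density. For a signed measure $\mu=\mu^+-\mu^-$, let $|\mu|=\mu^++\mu^-$, let $\|\mu\|$ be the total mass of $|\mu|$, and let $\mu(R)=\int R\,\mathrm d\mu$. The space of bivariate polynomials of total degree at most $k$ is $\cP_k$, and $\mu\equiv_k\nu$ means that $\mu(R)=\nu(R)$ for all $R\in\cP_k$. The \emph{quadrant function} $Q(t_1,t_2)$ is $+1$ if $t_1>0$ and $t_2>0$, and $-1$ otherwise. We fix the parameters
\[
\Lambda=2^{10},\qquad T=12\sqrt k,\qquad \theta=\Lambda^{-k}/2 .
\]

\begin{definition}[Consistency]
A signed measure or real function is \emph{consistent} with a $\{\pm1\}$-valued function $f$ if it is nonnegative on $f^{-1}(1)$ and nonpositive on $f^{-1}(-1)$.
\end{definition}

For $\eta\in(0,1/2)$ and $\delta\in(0,1]$, we use the quantity
\begin{equation}\label{eq:eta}
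\eta_\delta=\frac{(1+\delta)\eta}{1+\delta\eta},\qquad\text{for which}\qquad 1-\eta_\delta=\frac{1-\eta}{1+\delta\eta}\quad\text{and}\quad \frac{\delta\eta}{3}\le\eta_\delta-\eta\le\delta\eta .
\end{equation}

\noindent{\bf Additional Background on the SQ Model}
We need the hidden-subspace construction in a labeled form.

\begin{definition}[Hidden Plane Distribution]
Let $A_+,A_-$ be distributions on $\R^2$, let $\pi\in(0,1)$, and let $\bV\in\R^{2\times d}$ have orthonormal rows. Under $D_{\bV}$, the label $y$ is $+1$ with probability $\pi$. Given $y$, the vector $\bV\bx$ has law $A_y$, and the component of $\bx$ orthogonal to the rows of $\bV$ is an independent standard Gaussian. Under $D_0$, the label has the same law and $\bx\sim\cN(\mathbf 0,\bI_d)$ is independent of it.
\end{definition}

\begin{fact}\label{fact:sq}
There is a constant $c_0\in(0,1/2)$ such that the following holds for $1\le k\le d^{c_0}$. If $A_\pm\equiv_kG$ and $A_\pm\le2G$, then an SQ algorithm that distinguishes $D_0$ from the family $\{D_{\bV}\}$ uses $2^{d^{\Omega(1)}}$ queries or some query of tolerance at most $d^{-c_0k}$.
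\end{fact}

\noindent Appendix~\ref{app:sq} derives this from~\cite{FGR+13,DKPZ21}.

\section{SQ Lower Bound for Two Halfspaces}\label{sec:sq}

We prove Theorem~\ref{thm:sq} by showing that an SQ algorithm cannot even detect that the labels depend on the examples.

\begin{theorem}[SQ Lower Bound; Testing Version]\label{thm:test}
Let $C$ be a sufficiently large absolute constant, $1\le k\le d^{c_0}$, $0<\delta\le2^{-Ck^2}$ and $\eta\in(0,1/2)$. Consider the following two hypotheses.
\begin{enumerate}[leftmargin=*]
\item Null: $\bx\sim\cN(\mathbf 0,\bI_d)$, and $y$ is independent of $\bx$ with $\Pr[y=1]=\eta_\delta$.
\item Alternative: $(\bx,y)$ is $\eta$-Massart for an intersection of two halfspaces.
\end{enumerate}
An SQ algorithm that distinguishes them uses $2^{d^{\Omega(1)}}$ queries or some query of tolerance at most $d^{-c_0k}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
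Set $\delta=12\eps/\eta$ and $k=\lfloor\sqrt{\log_2(1/\eps)/(4C)}\rfloor$. Then $\delta\le12\sqrt\eps\,(1-2\eta)\le\eps^{1/4}\le2^{-Ck^2}$, and \eqref{eq:eta} gives $\eta+4\eps\le\eta_\delta\le1/2$. Run the learner, and query the error of its hypothesis with tolerance $\eps$. Under the alternative, the answer is at most $\eta+2\eps$ when the learner succeeds. Under the null, every hypothesis has error at least $\eta_\delta$, so the answer is at least $\eta+3\eps$. Since $\log(1/\eps)\le c\log^2d$, we have $k\le d^{c_0}$ and $\eps>d^{-c_0k}$. So the conclusion of Theorem~\ref{thm:test} applies to the queries of the learner itself.
\end{proof}

Theorem~\ref{thm:test} follows from Fact~\ref{fact:sq}, with $\pi=\eta_\delta$, and the next proposition. The target function of $D_{\bV}$ is $\bx\mapsto f(\bV\bx)$.

\begin{proposition}\label{prop:main}
Let $k\ge1$, $0<\delta\le2^{-Ck^2}$ and $f(x)=Q(x_1-2T,x_2-2T)$. There are distributions $A_+,A_-$ on $\R^2$ with the following properties.
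\begin{enumerate}[leftmargin=*]
\item $A_\pm\equiv_kG$ and $A_\pm\le2G$.
\item For every $\eta\in(0,1/2)$, if $\Pr[y=1]=\eta_\delta$ and $x\sim A_y$, then $(x,y)$ is $\eta$-Massart for $f$.
\item Both are supported in $[-3T,3T]^2$, at distance at least $\theta$ from the lines $x_1=2T$ and $x_2=2T$.
\end{enumerate}
\end{proposition}

The proof combines two lemmata. The first builds the part near the corner. For integers $a_1,a_2\ge0$ with $a_1+a_2\le k$ and signs $\sigma\in\{\pm1\}^2$, define the \emph{cell}
\[
J_{a,\sigma}=\{t\in\R^2:\ \Lambda^{a_i}\le\sigma_it_i\le2\Lambda^{a_i}\ \text{ for } i=1,2\}.
\]
The cells are disjoint and have area at least $1$. On each cell $J$, the function $Q$ takes a single value $Q(J)$.

\begin{lemma}\label{lem:quadrant}
Fix a probability measure $\nu_J$ on every cell $J$. For every linear functional $\cL$ on $\cP_k$ there are coefficients $\lambda_J\ge0$ such that $\psi=\sum_J\lambda_JQ(J)\nu_J$ satisfies $\psi(R)=\cL(R)$ for all $R\in\cP_k$, and
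\[
\|\psi\|\le2\sum_{a_1+a_2\le k}|\cL(t_1^{a_1}t_2^{a_2})| .
\]
\end{lemma}

The second builds the bulk, which hides any sufficiently light measure.

\begin{lemma}\label{lem:bulk}
Let $\mu$ be a measure on $[-3T,3T]^2$ with $\|\mu\|\le e^{-110k}$. There is a measure $B$ supported on $[-T,T]^2$ with $0\le B\le\frac32G$ and $B+\mu\equiv_kG$.
\end{lemma}

\noindent We prove them in Sections~\ref{sec:quadrant} and~\ref{sec:bulk}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Use the coordinates $t$ defined by $x=(2T,2T)+\theta t$, so that $f(x)=Q(t)$. On every cell, $\theta\le|x_i-2T|\le1$ for $i=1,2$. Thus the cells lie in $[-3T,3T]^2$ and avoid $[-T,T]^2$.

Apply Lemma~\ref{lem:quadrant} with $\nu_J$ uniform on $J$ and $\cL(R)=\E_{x\sim G}[R(t(x))]$. On monomials, $|\cL|\le O(T/\theta)^k=2^{O(k^2)}$. In the coordinates $x$, we obtain a signed measure $\psi$ that is consistent with $f$ and satisfies $\psi\equiv_kG$ and $\|\psi\|\le2^{O(k^2)}$. The density of $|\psi|$ is at most $\theta^{-2}\|\psi\|$, while $G\ge2^{-O(k)}$ on $[-3T,3T]^2$. Therefore, if $C$ is large enough,
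\[
\delta\|\psi\|\le e^{-110k}\qquad\text{and}\qquad\delta|\psi|\le G .
\]
Let $B$ be given by Lemma~\ref{lem:bulk} for $\mu=\delta\psi^-$, and set
\[
A_-=B+\delta\psi^-,\qquad A_+=\frac{B+\delta\psi^+}{1+\delta}.
\]
Both are nonnegative. We have $A_-\equiv_kG$ and $(1+\delta)A_+=A_-+\delta\psi\equiv_k(1+\delta)G$. In particular, both are probability measures. Since $B$ and $\psi$ have disjoint supports, $A_\pm\le2G$. This proves the first item, and the third is clear.

For the second item, \eqref{eq:eta} shows that the joint densities of $(x,+1)$ and $(x,-1)$ are
\[
\frac{\eta\,(B+\delta\psi^+)}{1+\delta\eta}\qquad\text{and}\qquad\frac{(1-\eta)(B+\delta\psi^-)}{1+\delta\eta}.
\]
On $[-T,T]^2$ we have $f=-1$ and $\Pr[y=1\mid x]=\eta$. On the cells, $B=0$, and so $y=f(x)$ by the consistency of $\psi$.
\end{proof}

\begin{remark}\label{rem:margin}
Condition the component of $\bx$ orthogonal to the hidden plane on having norm at most $2\sqrt d$. This preserves the law of $y$ given $\bx$. It moves $D_{\bV}$ by $e^{-\Omega(d)}$ in total variation, which is negligible compared with $d^{-c_0k}$, so the lower bound is unaffected. After scaling by $\Theta(1/\sqrt d)$, the examples lie in the unit ball, their law is factorizable, and both halfspaces have margin $\Omega(\theta/\sqrt d)$. In Theorem~\ref{thm:sq} we have $k=O(\log d)$, so the margin is $1/\poly(d)$. These are the distributional assumptions of~\cite{DMRT25}.
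\end{remark}

\subsection{Proof of Theorem~\ref{thm:relu}}

Consider the planar network
\[
g(x)=\relu\Big(x_1+\frac{x_2}4-\frac{3T}2\Big)-\relu\Big(x_1-\frac{x_2}4-\frac{3T}2\Big)-\relu\Big(\frac{x_1}2-T\Big).
\]
It vanishes on $[-T,T]^2$. Now use the coordinates $t$ defined by $x=(2T+\theta(t_1-t_2),\,\theta t_1)$. On every cell, $|x_1-2T|\le2$ and $|x_2|\le1$. The first two units are active there, so $g=\frac\theta2\min(t_1,t_2)$. Hence, on the cells, $g$ has sign $Q(t)$ and $\theta/2\le|g|\le1/2$.

Let each $\nu_J$ be uniform, and pick a cell $J_0$ with $Q(J_0)=1$. Apply Lemma~\ref{lem:quadrant} to $\cL=-\nu_{J_0}$ and add $\nu_{J_0}$ to the result. The sum is nonzero, because both terms are consistent with $Q$. After normalizing, we have a signed measure $\psi\equiv_k0$ with $\|\psi\|=1$ that has the sign of $g$. In the coordinates $x$, the density of $|\psi|$ is at most $\theta^{-2}$.

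Put $\mu=\delta|\psi|/|g|$ with $\delta=2^{-C'k}$. For a large constant $C'$, we have $\|\mu\|\le e^{-110k}$ and $\mu\le G$. Let $B$ be given by Lemma~\ref{lem:bulk}. Draw $x\sim A=B+\mu$ and $y\in\{\pm1\}$ with $\E[y\mid x]=g(x)$. Since $gA=\delta\psi\equiv_k0$, the label is unbiased, and the conditional laws of $x$ are
\[
A_\pm=(1\pm g)A=A\pm\delta\psi\equiv_kG,\qquad\text{with } A_\pm\le\tfrac32G .
\]
Moreover, $\E[g^2]=\delta\int|g|\,\mathrm d|\psi|\ge\delta\theta/2$. This is at least $4\eps$ for a suitable $k=\Theta(\log(1/\eps))$.

Run the learner on $D_{\bV}$ or $D_0$, with $\pi=1/2$, and clip its output $h$ to $[-1,1]$. Clipping does not increase the loss. Under $D_{\bV}$, writing $g$ for $g(\bV\bx)$, a successful run gives
\[
\E[yh]=\E[gh]\ge\tfrac12\big(\E[g^2]-\E[(h-g)^2]\big)\ge\tfrac32\eps .
\]
Under $D_0$ we have $\E[yh]=0$. One more query, of tolerance $\eps/2>d^{-c_0k}$, separates the two cases, and Fact~\ref{fact:sq} completes the proof. As in Remark~\ref{rem:margin}, the examples may be taken to have norm $O(\sqrt d)$.\qed

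\section{Proof of Lemma~\ref{lem:quadrant}}\label{sec:quadrant}

We show that every polynomial is dominated by a single monomial on some four cells, and then apply duality. For $R=\sum_ar_at^a\in\cP_k$, where $t^a=t_1^{a_1}t_2^{a_2}$, let
\[
N(R)=\max_a|r_a|\,\Lambda^{(a_1^2+a_2^2)/2}.
\]

\begin{claim}\label{cl:dominant}
For every $R\in\cP_k$ there is a cell $J$ such that $Q(J)R(t)\ge N(R)/2$ for all $t\in J$.
\end{claim}

\begin{proof}
Assume $R\ne0$, and let $a$ attain the maximum in $N(R)$. Let $t\in J_{a,\sigma}$ for any $\sigma$. For every other exponent $a+j$,
\[
\frac{|r_{a+j}t^{a+j}|}{|r_at^a|}\le\prod_{i=1}^2\Lambda^{(a_i^2-(a_i+j_i)^2)/2}\,|t_i|^{j_i}\le\prod_{i=1}^22^{|j_i|}\Lambda^{-j_i^2/2}\le16^{-|j_1|-|j_2|}.
\]
The sum of the right side over all nonzero integer vectors $j$ is $(17/15)^2-1<1/2$. Thus $R(t)$ has the sign of $r_a\sigma^a$, and $|R(t)|\ge\frac12|r_a|\Lambda^{a_1^2+a_2^2}\ge N(R)/2$.

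The product of the four numbers $Q(\sigma)\sigma^a$, over $\sigma\in\{\pm1\}^2$, is $-1$. So both signs occur among them. Choose $\sigma$ for which $Q(\sigma)\sigma^a$ is the sign of $r_a$, and take $J=J_{a,\sigma}$.
\end{proof}

Let $W=2\sum_a|\cL(t^a)|$. Every coefficient of $R$ is at most $N(R)$ in magnitude, so Claim~\ref{cl:dominant} gives
\[
\cL(R)\le\frac W2N(R)\le W\max_JQ(J)\nu_J(R)\qquad\text{for all }R\in\cP_k .
\]
Hence no hyperplane in the dual space of $\cP_k$ strictly separates $\cL$ from the convex hull of the finitely many functionals $WQ(J)\nu_J$. So $\cL$ lies in this hull, which is the statement of the lemma.\qed

\section{Proof of Lemma~\ref{lem:bulk}}\label{sec:bulk}

We truncate $G$ to $\Omega=[-T,T]^2$ and repair the moments with a polynomial. Let $(h_a)$ be the orthonormal Hermite basis of $\cP_k$. It has $m=\binom{k+2}2\le3^k$ elements. Cauchy's estimate for the generating function $e^{xu-u^2/2}$ on the circle $|u|=\sqrt j$ bounds the normalized univariate Hermite polynomial of degree $j\ge1$ by $\sqrt{j!}\,j^{-j/2}e^{|x|\sqrt j+j/2}$. Consequently,
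\begin{equation}\label{eq:hermite}
|h_a(x)|\le\exp\big(\sqrt k\,\|x\|_1+k/2\big).
\end{equation}
This is at most $e^{25k}$ on $\Omega$ and at most $e^{73k}$ on $[-3T,3T]^2$. Also, $G(\Omega^c)\le4e^{-T^2/2}=4e^{-72k}$.

We look for $B=(1+R)\one_\Omega G$ with $R=\sum_ar_ah_a$. The condition $B+\mu\equiv_kG$ is the linear system $\Gamma r=v$, where
\[
\Gamma_{ab}=\E_G[h_ah_b\one_\Omega],\qquad v_a=\E_G[h_a\one_{\Omega^c}]-\mu(h_a).
\]
By \eqref{eq:hermite}, Cauchy--Schwarz and the bound $\E_G[e^{4\sqrt k|x_1|}]\le2e^{8k}$, every entry of $\Gamma-\bI$ has magnitude at most $e^k\cdot2e^{8k}\cdot2e^{-36k}=4e^{-27k}$. Hence $\|\Gamma-\bI\|_{\mathrm{op}}\le1/2$, and the system has a solution with $\|r\|_2\le2\|v\|_2$. By Cauchy--Schwarz again,
\[
|v_a|\le2e^{-36k}+e^{73k}e^{-110k}\le3e^{-36k}.
\]
Therefore, on $\Omega$, we have $|R|\le\sqrt m\,e^{25k}\|r\|_2\le6\cdot3^ke^{-11k}<1/2$. It follows that $0\le B\le\frac32G$.\qed

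\section{LPN Hardness for Two Halfspaces}\label{sec:lpn}

We identify $\{0,1\}^\kappa$ with $\F_2^\kappa$ and with the subsets of $[\kappa]$, and write $\chi_S(z)=(-1)^{\langle S,z\rangle}$. For $g:\{0,1\}^\kappa\to\R$, let $\|g\|=\sum_z|g(z)|$ and $\hat g(S)=2^{-\kappa}\sum_zg(z)\chi_S(z)$. Let $g^{\ge k}=\sum_{|S|\ge k}\hat g(S)\chi_S$.

The proof of Theorem~\ref{thm:lpn} again has two ingredients. The first is a Boolean version of Lemma~\ref{lem:quadrant} in which the positive region is a tiny part of the cube.

\begin{lemma}\label{lem:cube}
Let $\kappa$ be even with $50k^2\le\kappa\le2^k$. There is an explicit intersection of two halfspaces $f:\{0,1\}^\kappa\to\{\pm1\}$, with integer weights and thresholds of magnitude at most $k\Lambda^k$, such that:
\begin{enumerate}[leftmargin=*]
\item $|f^{-1}(1)|\le2^{O(k^2)}$.
\item Let $\cL$ be a linear functional on the polynomials $R:\{0,1\}^\kappa\to\R$ of degree at most $k$, with $|\cL(R)|\le\max_z|R(z)|$. Then there is a function $F$ consistent with $f$ such that $\|F\|\le2^{O(k^2)}$ and $\sum_zF(z)R(z)=\cL(R)$ for all such $R$.
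\end{enumerate}
\end{lemma}

The second turns LPN samples into samples from a prescribed density. Let $\K$ be the field with $2^\kappa$ elements and $\Tr:\K\to\F_2$ its trace. Fix distinct $\alpha_1,\dots,\alpha_\kappa\in\K$. Let $n=k\kappa$, and identify $\F_2^n$ with $\K^k$. The secret functional can be written as $\langle v,s\rangle=\Tr(\sum_{e=0}^{k-1}s_ev_e)$ for unique $s_0,\dots,s_{k-1}\in\K$. For $\omega\in\K^\kappa$, define $z(\omega)\in\{0,1\}^\kappa$ by
\begin{equation}\label{eq:z}
z_j(\omega)=\Tr\Big(\omega_j\sum_{e=0}^{k-1}s_e\alpha_j^e\Big).
\end{equation}
Densities on $\K^\kappa$ are taken relative to the uniform distribution.

\begin{lemma}\label{lem:sampler}
Let $\rho=1-2\zeta$, let $k$ be sufficiently large in terms of $\zeta$, and let $r\ge1$, $\kappa=10rk$ and $H=(1+\rho)^r-1$. For every $g:\{0,1\}^\kappa\to\R_{\ge0}$ with $\|g\|\le H/2$ there is a procedure that uses the $\mathrm{LPN}_{n,\zeta}$ oracle and outputs $\omega\in\K^\kappa$ such that:
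\begin{enumerate}[leftmargin=*]
\item In the null case, $\omega$ is uniform.
\item In the planted case with any secret $s\ne0$, the density of $\omega$ is $1+g^{\ge k}(z(\omega))$.
\end{enumerate}
Given the table of $g$, the procedure can be simulated to total variation error $\xi$ in time $\poly(2^\kappa/\xi)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lpn}]
Let $k$ be large in terms of $\eta$ and $\zeta$. For any $\kappa$ allowed in Lemma~\ref{lem:cube}, let $Z=f^{-1}(1)$ and consider
\[
\cL(R)=2^{-\kappa}\sum_zR(z)-\frac2{\eta^2}\sum_{z\in Z}R(z).
\]
Apply the lemma to $\cL/(1+2|Z|/\eta^2)$, undo the scaling, and add $(2/\eta^2)\one_Z$. With $\delta=2^{-\kappa}$, this gives a function $F$ such that
\begin{equation}\label{eq:F}
F\ge2/\eta^2\text{ on }Z,\qquad F\le0\text{ off }Z,\qquad F=\delta+F^{\ge k},\qquad\|F\|\le2^{C_1k^2},
\end{equation}
where $C_1$ is an absolute constant. Choose $r=\Theta(k^2)$ with $H\ge2\cdot2^{C_1k^2}$, and fix $\kappa=10rk=\Theta(k^3)$, which is allowed for large $k$. The conditions \eqref{eq:F} form a linear program, so we can find $F$ in time $2^{O(\kappa)}$.

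Given an LPN instance, take the least $k$ for which $k\kappa$ is at least its dimension. Pad every $v$ with fresh random bits, which amounts to padding the secret with zeros. We may thus assume $n=k\kappa$, so that $\kappa=\Theta(n^{3/4})$. We ignore the event $s=0$, whose probability is exponentially small.

\medskip\noindent{\bf The examples.}
Let $g_+=F^+/(1+\delta)$ and $g_-=F^-$, and put $q_\pm=1+g_\pm^{\ge k}$. By \eqref{eq:F},
\begin{equation}\label{eq:q}
(1+\delta)q_+-q_-=\delta+F^{\ge k}=F .
\end{equation}
To generate an example, draw $y$ with $\Pr[y=1]=\eta_\delta$, and obtain $\omega$ from Lemma~\ref{lem:sampler} applied to $g_y$. Let $d=\kappa2^\kappa$, and let $\bx\in\{0,1\}^d$ have coordinates $x_{j,u}=\one[\omega_j=u]$ for $j\in[\kappa]$ and $u\in\K$. The bit $z_j(\omega)$ depends only on $\omega_j$, so it is a sum of some of the coordinates $x_{j,u}$. Thus $f(z(\omega))$ is an intersection of two halfspaces in $\bx$, with integer weights and thresholds of magnitude at most $k\Lambda^k\le d$.

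\medskip\noindent{\bf The noise condition.}
Consider the planted case and write $z=z(\omega)$. By \eqref{eq:eta} and \eqref{eq:q}, the joint densities of $(\omega,+1)$ and $(\omega,-1)$ are
\[
\frac{\eta\,(q_-(z)+F(z))}{1+\delta\eta}\qquad\text{and}\qquad\frac{(1-\eta)\,q_-(z)}{1+\delta\eta}.
\]
Both are nonnegative, being the densities of an actual sampler. If $z\notin Z$, then $F(z)\le0$ and so $\Pr[y=1\mid\omega]\le\eta$. If $z\in Z$, then $g_-(z)=0$, and therefore
\[
q_-(z)=1-\sum_{|S|<k}\hat g_-(S)\chi_S(z)\le1+(\kappa+1)^k\,2^{-\kappa}\,2^{C_1k^2}\le2 .
\]
In this case $\Pr[y=-1\mid\omega]\le q_-(z)/(\eta F(z))\le\eta$. So the examples are $\eta$-Massart.

\medskip\noindent{\bf The distinguisher.}
For large $k$, \eqref{eq:eta} gives $\eta+4/d\le\eta_\delta\le1/2$. Run the learner, and estimate the error of its hypothesis to within $1/d$ on $O(d^2)$ fresh examples. Answer ``planted'' if the estimate is at most $\eta+2/d$. Answer ``null'' otherwise, or if a time bound is exceeded. In the planted case, the hypothesis has error at most $\eta+1/d$ with probability at least $2/3$. In the null case, $\bx$ is independent of $y$, so every hypothesis has error at least $\eta+4/d$. The distinguisher thus has constant advantage. It keeps a constant advantage if each example is simulated to error $\xi=1/\poly(\Time(d))$, and then it runs in time $\poly(\Time(d))$.
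\end{proof}

\subsection{Proof of Lemma~\ref{lem:cube}}

Let $M=\Lambda^k=2^{10k}$, and split $z$ into halves $z^1,z^2$. We read a half as a pair $(Y,u)$. Here $Y=(Y_0,\dots,Y_k)$ is a list of integers in $[0,M)$, written in binary, and $u$ consists of the remaining $\kappa/2-10k(k+1)\ge3k$ bits. With $|u|$ denoting Hamming weight, define
\[
p(Y,u)=\sum_{l=0}^kY_l-M(|u|-k),\qquad f(z)=Q\big(p(z^1),p(z^2)\big).
\]
If $p>0$ then $|u|\le2k$. Hence $|f^{-1}(1)|\le(M^{k+1}\kappa^{2k})^2\le2^{O(k^2)}$, which is the first item.

For an integer $t$ with $|t|\le kM$, define a distribution $\mu_t$ on halves as follows. Draw $Y$ uniformly subject to $\sum_lY_l\equiv t\pmod M$. Then draw $u$ uniformly among the strings of weight $k+(\sum_lY_l-t)/M$, which is an integer between $0$ and $3k$. The support of $\mu_t$ is exactly $\{p=t\}$, and each of its points has mass at least $M^{-k}\kappa^{-3k}\ge2^{-13k^2}$.

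\begin{claim}\label{cl:poly}
If $R$ has degree at most $k$ on $\{0,1\}^\kappa$, then $(t_1,t_2)\mapsto(\mu_{t_1}\otimes\mu_{t_2})(R)$ agrees with a polynomial in $\cP_k$.
\end{claim}

\begin{proof}
It suffices to show that a monomial of degree $j\le k$ on one half has an expectation of degree at most $j$ in $t$. Given $Y$, the expectation of a product of $i$ distinct bits of $u$ is a fixed polynomial of degree $i$ in $|u|$, and $|u|$ is affine in $t$ and the bits of $Y$. So the conditional expectation of the monomial is a polynomial of degree at most $j$ in $t$ and the bits of $Y$. Each of its terms involves at most $k$ of the numbers $Y_0,\dots,Y_k$. Any $k$ of these are independent and uniform, whatever $t$ is. Averaging over $Y$ proves the claim.
\end{proof}

\begin{claim}\label{cl:local}
Let $w\in\{0,1\}^\kappa$ satisfy $|p(w^1)|,|p(w^2)|\le kM$. There is a function $\Psi_w$ that is consistent with $f$, is orthogonal to all polynomials of degree at most $k$, and satisfies $|\Psi_w(w)|\ge1$ and $\|\Psi_w\|\le2^{O(k^2)}$.
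\end{claim}

\begin{proof}
Let $t^*=(p(w^1),p(w^2))$. Apply Lemma~\ref{lem:quadrant} to the functional $R\mapsto-Q(t^*)R(t^*)$, where the measure on $J_{a,\sigma}$ is the point mass at $(\sigma_1\Lambda^{a_1},\sigma_2\Lambda^{a_2})$. Add an atom of weight $Q(t^*)$ at $t^*$. The result is a signed measure $\psi\equiv_k0$ on the integer points of $[-kM,kM]^2$. It is consistent with $Q$, it has $|\psi(t^*)|\ge1$, and $\|\psi\|\le1+2\cdot3^k(kM)^k$. Take
\[
\Psi_w=2^{26k^2}\sum_t\psi(t)\,\mu_{t_1}\otimes\mu_{t_2}.
\]
Orthogonality follows from Claim~\ref{cl:poly}. The other properties hold because the measures $\mu_{t_1}\otimes\mu_{t_2}$ have disjoint supports, on which $f=Q(t)$, and their atoms have mass at least $2^{-26k^2}$.
\end{proof}

We now prove the second item. Let $z^\circ$ have $Y=0$ and $|u|=k$ in both halves, so that $p$ vanishes on both. Let $\mathcal B$ be the Hamming ball of radius $k$ around $z^\circ$. Flipping a bit changes $p$ by at most $M$, so Claim~\ref{cl:local} applies to every $w\in\mathcal B$. By M\"obius inversion, every $R$ of degree at most $k$ satisfies
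\[
R(z)=\sum_{|S|\le k}\Big(\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}R(z^\circ\oplus S')\Big)\prod_{j\in S}(z_j\oplus z_j^\circ).
\]
Each product has degree at most $k$ and takes values in $\{0,1\}$. Applying $\cL$, we get $\cL(R)=\sum_wF_0(w)R(w)$ for a function $F_0$ supported on $\mathcal B$ with $\|F_0\|\le2^k(\kappa+1)^k$. Set
\[
F=F_0+\sum_{w\in\mathcal B}|F_0(w)|\,\Psi_w .
\]
Then $F$ also represents $\cL$, and $\|F\|\le2^{O(k^2)}$. Outside $\mathcal B$, every term is consistent with $f$. At $w\in\mathcal B$, we have $f(w)F(w)\ge-|F_0(w)|+|F_0(w)|\,|\Psi_w(w)|\ge0$.\qed

\subsection{Proof of Lemma~\ref{lem:sampler}}

Let $X$ be a binary matrix with rows $X_1,\dots,X_{r'}\in\F_2^\kappa$. Call $X$ \emph{good} if the $r'k$ vectors $(X_{lj}\alpha_j^e)_{j\in[\kappa]}$, for $l\in[r']$ and $0\le e<k$, are linearly independent over $\K$. By the Vandermonde determinant, a single row is good if and only if its weight is at least $k$. If $X$ is good, then every nonempty sum of its rows is good, and so has weight at least $k$.

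\begin{claim}\label{cl:basic}
Given a good $X$ and $w\in\{0,1\}^\kappa$, we can sample $\omega$ that is uniform in the null case and has density $\prod_l\big(1+\rho\,\chi_{X_l}(z(\omega)\oplus w)\big)$ in the planted case with $s\ne0$.
\end{claim}

\begin{proof}
For each $l$, call the oracle until it returns a pair $(v_l,\beta_l)$ with $\beta_l=\langle X_l,w\rangle$. Output a uniformly random solution $\omega$ of the system
\[
\sum_jX_{lj}\alpha_j^e\,\omega_j=v_{l,e}\qquad(l\in[r'],\ 0\le e<k).
\]
The linear map $\omega\mapsto(v_l)_l$ is surjective, so the density of $\omega$ is the product of the densities of the $v_l$ relative to the uniform distribution. In the null case these equal $1$. In the planted case the oracle's bit is unbiased, and $v_l$ has density $1+\rho(-1)^{\langle v_l,s\rangle+\beta_l}$. Finally, \eqref{eq:z} gives $\langle v_l,s\rangle=\langle X_l,z(\omega)\rangle$.
\end{proof}

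\begin{claim}\label{cl:good}
A uniformly random $X\in\F_2^{r\times\kappa}$ fails to be good with probability at most $\rho/H$.
\end{claim}

\begin{proof}
We need the vectors $(X_{lj}\alpha_j^e)_{l,e}$, for $j\in[\kappa]$, to span $\K^{rk}$. Reveal the columns of $X$ one at a time, in an adaptive order. Suppose that the revealed vectors do not span, and that at least $k$ columns remain. Take a nonzero $(\gamma_{l,e})$ orthogonal to the revealed vectors, and put $\gamma_l(\alpha)=\sum_e\gamma_{l,e}\alpha^e$. Some $\gamma_{l_0}$ is a nonzero polynomial of degree less than $k$, so $\gamma_{l_0}(\alpha_j)\ne0$ for some remaining column $j$. Reveal that column. With probability at least $1/2$ we have $\sum_lX_{lj}\gamma_l(\alpha_j)\ne0$, and the rank increases.

We can take $\kappa-k\ge9rk$ such steps. By Hoeffding's inequality, the failure probability is at most $\Pr[\mathrm{Bin}(9rk,1/2)<rk]\le e^{-rk}$. For large $k$, this is at most $\rho2^{-r}\le\rho/H$.
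\end{proof}

Fix $w$. We create a spike at $w$ by mixing two samplers. The first draws a uniform $X\in\F_2^{r\times\kappa}$. It applies Claim~\ref{cl:basic} if $X$ is good, and outputs a uniform $\omega$ otherwise. Expanding the product, and writing $z=z(\omega)$, its density in the planted case is
\[
1+\sum_Sh_S\,\chi_S(z\oplus w),\qquad h_S=\sum_{\emptyset\ne I\subseteq[r]}\rho^{|I|}\Pr\Big[X\text{ is good and }\sum_{l\in I}X_l=S\Big].
\]
We have $h_S=0$ when $|S|<k$. Each sum $\sum_{l\in I}X_l$ is uniform, so $h_S\le H2^{-\kappa}$. By Claim~\ref{cl:good},
\[
\sum_S(H2^{-\kappa}-h_S)=H\Pr[X\text{ is not good}]\le\rho .
\]
The second sampler makes up this deficit. It selects each $S$ with $|S|\ge k$ with probability $(H2^{-\kappa}-h_S)/\rho$, and applies Claim~\ref{cl:basic} to the single row $S$. With the remaining probability it outputs a uniform $\omega$. The equal mixture of the two samplers has density
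\[
1+\frac H2\,2^{-\kappa}\sum_{|S|\ge k}\chi_S(z\oplus w)=1+\frac H2\,(\one_{\{w\}})^{\ge k}(z).
\]
Finally, select each $w$ with probability $2g(w)/H$ and run this mixture, and with the remaining probability output a uniform $\omega$. By linearity, the density in the planted case is $1+g^{\ge k}(z)$. In the null case every branch is uniform.

It remains to bound the running time. Each $h_S$ is the mean of a function of $X$ that is bounded by $H\le2^\kappa$ and computable in time $2^{O(\kappa)}$. By sampling, we can estimate all of them to accuracy $\rho\,\xi\,2^{-\kappa}/10$, except with probability $\xi/10$, in time $\poly(2^\kappa/\xi)$. We clip and, if necessary, renormalize the resulting selection probabilities. We also stop each loop in Claim~\ref{cl:basic} after $O(\log(r/\xi))$ calls. Together, these changes move the output by at most $\xi$ in total variation. The rest is linear algebra over $\K$.\qed

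\appendix

\section{Additional Preliminaries}\label{app:sq}

The correlation of distributions $D_1,D_2$ relative to $D$ is $\chi_D(D_1,D_2)=\int D_1D_2/D-1$. For a distribution $A$ on $\R^2$ and $\bV\in\R^{2\times d}$ with orthonormal rows, let $P_{A,\bV}$ be the law under which $\bV\bx\sim A$ and the orthogonal component of $\bx$ is an independent standard Gaussian. We use three known results, in the form recorded in~\cite[Appendix A]{DKPZ24}.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item \cite{DKPZ21} If $A\equiv_kG$, then $|\chi_{\cN(\mathbf 0,\bI_d)}(P_{A,\bU},P_{A,\bV})|\le\|\bU\bV^\top\|_{\mathrm{op}}^{k+1}\,\chi_G(A,A)$.
\item \cite{DKPZ21} There are $2^{d^{\Omega(1)}}$ matrices in $\R^{2\times d}$ with orthonormal rows such that any two distinct ones satisfy $\|\bU\bV^\top\|_{\mathrm F}\le O(d^{-1/10})$.
\item \cite{FGR+13} Suppose that $D_1,\dots,D_m$ satisfy $|\chi_D(D_i,D_j)|\le\gamma$ for $i\ne j$ and $\chi_D(D_i,D_i)\le\beta$, where $\beta>\gamma$. Then an SQ algorithm that distinguishes $D$ from this family uses $\Omega(m\gamma/\beta)$ queries or some query of tolerance at most $\sqrt{2\gamma}$.
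\end{enumerate}

\subsection{Proof of Fact~\ref{fact:sq}}

The bound $A_\pm\le2G$ gives $\chi_G(A_\pm,A_\pm)\le1$. The label has the same law under $D_0$, $D_{\bU}$ and $D_{\bV}$, so
\[
\chi_{D_0}(D_{\bU},D_{\bV})=\pi\,\chi_{\cN(\mathbf 0,\bI_d)}(P_{A_+,\bU},P_{A_+,\bV})+(1-\pi)\,\chi_{\cN(\mathbf 0,\bI_d)}(P_{A_-,\bU},P_{A_-,\bV}).
\]
By (a), this has magnitude at most $\|\bU\bV^\top\|_{\mathrm{op}}^{k+1}$. For large $d$, the matrices in (b) therefore meet the hypothesis of (c) with $\beta=1$ and $\gamma=d^{-k/20}$. If $c_0$ is small enough and $k\le d^{c_0}$, then $\sqrt{2\gamma}\le d^{-c_0k}$ and $m\gamma=2^{d^{\Omega(1)}}$.\qed

\end{document}
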